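\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}
\newcommand{\at}{\widetilde\alpha}\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}\newcommand{\te}{\theta}\newcommand{\si}{\sigma}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]\newtheorem{prop}[lem]{Proposition}
\newtheorem{ithm}{Theorem}\newtheorem{icor}{Corollary}
\theoremstyle{definition}\newtheorem{irem}{Remark}
\begin{document}
\title{Minimal exponents and numerical data of log resolutions}
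\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $Z$ be a singular hypersurface in a smooth complex variety. We show that its minimal exponent is one of the quotients $\nu_i/N_i$ of the numerical data of any given log resolution. For rational singularities this settles the form of a question of Lichtin that remained open after the work of Koll\'ar and of Musta\c t\u a and Popa. The proof uses a vanishing theorem for the Milnor fibers of the coefficients of $f(x(t))$ on jet spaces. For isolated singularities in at least three variables, these Milnor fibers determine the minimal exponent.
\end{abstract}
\maketitle

\part*{Introduction}
\noindent
Let $X$ be a smooth complex algebraic variety of dimension $n$, and $Z=\{f=0\}\subset X$ a singular hypersurface. The \emph{minimal exponent} $\at_x(f)$ at $x\in Z$ is minus the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the Bernstein--Sato polynomial. It is $\infty$ at smooth points. Put $\at(f):=\min_x\at_x(f)$. Let $\pi:Y\to X$ be a log resolution of $(X,Z)$, by which we mean a projective one that is an isomorphism over $X\setminus Z$. Write
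$$\textstyle\pi^*Z=\sum_iN_iE_i,\qquad K_{Y/X}=\sum_i(\nu_i-1)E_i.$$
The log canonical threshold equals both $\min(\at(f),1)$ and $\min_i\nu_i/N_i$, see \cite{Ko}. So the resolution computes $\at(f)$ if $\at(f)\le1$.

The remaining case $\at(f)>1$ is that of rational singularities. Lichtin \cite{Li} proved that $\at(f)=(\nu_i+l)/N_i$ for some $i$ and some integer $l\ge0$. He asked whether $\at(f)$ is the minimum of the $\nu_i/N_i$ over the exceptional divisors. Koll\'ar \cite{Ko} observed that this minimum depends on $\pi$. Musta\c t\u a and Popa \cite{MP} showed that it is a lower bound. The question which remained is whether one can always take $l=0$. We prove the following.

\begin{ithm}\label{T1}
For every log resolution of a singular hypersurface, we have $\at(f)=\nu_i/N_i$ for some $i$.
\end{ithm}

Shrinking $X$, we get for each singular point $x$ an $i$ with $x\in\pi(E_i)$ and $\at_x(f)=\nu_i/N_i$.

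Take local coordinates centered at $x\in Z$. For $m\ge1$ set $U_m:=(t\C[t]/t^{m+1})^n$, and let $G_m:U_m\to\C$ be the coefficient of $t^m$ in $f(x(t))$. This is a weighted homogeneous polynomial, so $\{\Re G_m<0\}$ has the homotopy type of its Milnor fiber. Define
$$k_m(f,x):=2n+\inf\bigl\{k\mid H^k(U_m,\{\Re G_m<0\};\F_2)\ne0\bigr\}.$$
Theorem \ref{T1} is deduced from the following.

\begin{ithm}\label{T2}
If $n\ge3$, then $k_m(f,x)\ge2m\,\at_x(f)$ for all $m\ge1$ and $x\in Z$.
\end{ithm}

The same deduction shows that the slope is optimal.

\begin{icor}\label{C1}
If $n\ge3$ and $x$ is an isolated singular point, then $\at_x(f)=\inf_mk_m(f,x)/2m$.
\end{icor}

This is an analogue of Musta\c t\u a's formula for the log canonical threshold \cite{Mu}, with cohomology in place of dimension.

\begin{irem}
Chen and Musta\c t\u a \cite{CM} describe $\at(f)$ by direct images of logarithmic forms on $Y$. Davis, L\H orincz and Yang \cite{DLY} show that $-\at(f)$ is a pole of the Archimedean zeta function. The candidate poles of that function include the shifted numbers $-(\nu_i+l)/N_i$, so this does not give $l=0$. Theorem \ref{T1} would follow if $-\at(f)$ were a pole of Igusa's zeta function. We do not prove that.
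\end{irem}

\begin{irem}
The proof of Theorem \ref{T2} is symplectic. McLean \cite{Mc} read the log canonical threshold from the Floer cohomology of the iterates of the monodromy. The arc--Floer conjecture \cite{BFLN} predicts that this cohomology comes from jets. We need only a comparison in one direction, and get it by a linking argument in the style of \cite{HZ}. The degrees in Floer cohomology are then bounded by stability conditions whose central charges are oscillatory integrals. Such stability conditions are predicted by mirror symmetry, see \cite{Br}, \cite{Jo}, and the $A_2$ case is in \cite{BQS}. We construct those that we need. The foundations of Floer theory are quoted, in the form stated in Sections \ref{S3} and \ref{S6}.
\end{irem}

\begin{irem}
To pass from Theorem \ref{T2} to Theorem \ref{T1} we multiply classes on jet spaces by letting points collide, as in a factorization algebra \cite{BD}. Each exceptional divisor gives an operator, and the Koszul complex of these operators is acyclic. Theorem \ref{T2} allows us to discard the divisors with $\nu_i/N_i<\at(f)$. The form $f^{-\at(f)}dx$ then shows that the remaining ones cannot all satisfy $\nu_i/N_i>\at(f)$.
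\end{irem}

Part 1 collects facts on minimal exponents, stability conditions and Floer cohomology. Part 2 contains the proofs, first of Theorem \ref{T2} and then of Theorem \ref{T1} and Corollary \ref{C1}. Part 3 treats an example. The letters $c,C$ denote positive constants which may change from line to line.

\tableofcontents
\numberwithin{equation}{section}

\part{Preliminaries}

\section{Minimal exponent}\label{S1}
The minimal exponent is lower semicontinuous in families and is at most $n/2$ at singular points \cite{MP}. It is unchanged by restriction to a general hyperplane section, since the $V$-filtration commutes with such a restriction \cite{DMST}.

Let $B$ be a small ball around $0\in Z$, and $F\subset B$ the Milnor fiber. Suppose the singularity is isolated. For $\Gamma\in H_n(B,F)$ and a polynomial $g$, the integral $\int_\Gamma e^{-\la f}g\,dx$ has an asymptotic expansion in terms $\la^{-\alpha}(\log\la)^k$ with $\alpha\ge\at_0(f)$. The Brieskorn lattice contains all elementary sections of sufficiently large order. Hence there are polynomials $g_1,\dots,g_\mu$ such that
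\begin{equation}\label{1.1}
\|\Gamma\|\le|\la|^C\max_j\Bigl|\int_\Gamma e^{-\la f}g_j\,dx\Bigr|
\end{equation}
for $|\la|$ large and $\arg\la$ bounded. See \cite{AGV}, \cite{Ma} for these facts.

\begin{lem}\label{L1}
Assume $n\ge2$, $\ga:=\at_0(f)<\infty$, and $\at_x(f)>\ga$ for $x\ne0$. Then $f^{-\ga}dx$ has nonzero class in $H^n(B\setminus Z,L)$, where $L$ is the rank one local system in which it takes its values.
\end{lem}

\begin{proof}
Let $\bigoplus_k\cO\partial_t^k\delta$ be the graph module of $f$, with its $V$-filtration and the filtration $F_\bullet$ by the order in $\partial_t$. Write $\ga=p+\beta$ with $p\in\Z$ and $\beta\in[0,1)$. We have $\partial_t^p\delta\in V^\beta$, and $\partial_t^p\delta\in V^{>\beta}$ near $x$ if and only if $\at_x(f)>\ga$, see \cite{Sa3}, \cite{MP}. So the vanishing cycle module $M:=\operatorname{Gr}_V^\beta$ has $F_{p-1}M=0$. Moreover $F_pM$ is nonzero, is supported at $0$, and is generated by $\partial_t^p\delta$.

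Let $i$ be the inclusion of $0$. We use the theory of mixed Hodge modules \cite{Sa1}, \cite{Sa2}, with $F_\bullet$ normalized so that closed embeddings do not shift it. On a module with strict support, the lowest nonzero Hodge piece has the same support. Hence $F_p=0$ on each summand of $\operatorname{Gr}^WM$ with support of positive dimension. The functors $H^ki^*$ preserve this vanishing, because they are built from nearby and vanishing cycles. By d\'evissage, $F_pM$ maps isomorphically onto $F_pH^0i^*M$, and $F_{p-1}H^0i^*M=0$.

So $\partial_t^p\delta\,dx$ gives a nonzero class $A$ in $H^0i^*M$, which is a generalized eigenspace of the monodromy on $H^{n-1}(F)$. The logarithm $N$ of the unipotent part is strict and sends $F_k$ to $F_{k+1}$. Hence $A\notin\operatorname{Im}N$. The Wang sequence identifies $H^n(B\setminus Z,L)$ with $\operatorname{Coker}N$. Since $\partial_t$ is bijective on the Gauss--Manin system in this degree, $f^{-\ga}dx$ corresponds to a nonzero multiple of $A$.
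\end{proof}

\section{Stability conditions}\label{S2}
Let $\cC$ be a triangulated category whose Grothendieck group $K$ is free of finite rank. Fix a norm on $K_\R$. A stability condition $\si$ with central charge $Z$ is always assumed to satisfy $\|E\|\le C(\si)|Z(E)|$ for semistable $E$. The map $\si\mapsto Z$ is a local homeomorphism, and the ball of radius $c/C(\si)$ around $Z$ lifts uniquely. A stable object stays stable near $\si$. See \cite{Br}, \cite{Ba}. We write $\phi^+(E)$ and $\phi^-(E)$ for the largest and smallest Harder--Narasimhan phases.

\begin{lem}\label{L2}
Let $\si_u$ be a continuous family over a compact metric space, $q_u$ a continuous family of seminorms on $K_\R$, and $\chi$ a continuous function. For $\eta>0$, the function
$$\log q_u(E)-(1+\eta)\log|Z_u(E)|+\chi(u)$$
on pairs $(u,E)$ with $E$ $\si_u$-semistable attains its supremum at a pair with $E$ stable.
\end{lem}

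\begin{proof}
The function tends to $-\infty$ as $\|E\|\to\infty$, so finitely many classes matter. Suppose an object of bounded class is semistable at a point sufficiently close to $u$. Its Harder--Narasimhan factors at $u$ have bounded classes and nearly equal phases. So these phases are equal, and the object is semistable at $u$. Hence the supremum is attained. For the stable factors $E_j$ of $E$ we have $|Z(E)|=\sum|Z(E_j)|$ and $q(E)\le\sum q(E_j)$. So one of them gives at least the same value.
\end{proof}

\begin{lem}\label{L3}
Let $Z_b,W_b\in\Hom(K,\C)$ be holomorphic near a closed ball in $\C^2$. Any continuous lift of $Z_b$ to stability conditions over the boundary sphere extends uniquely over the ball. If $|W_b|\le C|Z_b|$ holds on semistable objects over the sphere, it holds over the ball.
\end{lem}

\begin{proof}
Suppose the lift extends over a slice $\{b_2={\rm const}\}$, which is a closed disk. Apply Lemma \ref{L2} with $q=\|\cdot\|$ or $q=|W_b|$, and $\chi=\eta|b_1|^2$. The maximizing object stays stable nearby, and its function is strictly subharmonic. So the maximum is on the boundary. Letting $\eta\to0$, we see that $C(\si_b)$ and $\sup|W_b/Z_b|$ obey the maximum principle on the disk.

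Thus $C(\si_b)$ is bounded independently of the slice. The set of $b_2$ for which the lift extends is therefore closed as well as open. It contains those $b_2$ for which the slice is a point.
\end{proof}

\begin{lem}\label{L4}
Let $S$ be an autoequivalence. Let $\si_u$, $u=\rho+i\te$, $\rho\ge\rho_0$, be a continuous family such that $S$ carries $\si_{u+2\pi i}$ to $\si_u$. Assume that $Z_u=\sum_\alpha e^{-\alpha u}p_\alpha(u)$ is a finite sum with real $\alpha\ge\ga$ and polynomials $p_\alpha$. Assume also that $C(\si_u)\le Ce^{C\rho}$ for $0\le\te\le2\pi$. Then for each $E$ and $\eta>0$ there is $C'$ with
$$\Hom(E,S^mE[k])=0\quad\text{for }m\ge0,\ k<2m(\ga-\eta)-C'.$$
\end{lem}

\begin{proof}
For some $d\ge2$ the vector $v=(Z,Z',\dots,Z^{(d-1)})$ satisfies $v'=Av$, where $A$ is a constant companion matrix with eigenvalues $-\alpha$. Its eigenvectors are the multiples of $(1,-\alpha,\alpha^2,\dots)$. Take $R>\max\alpha$ and a small $\ep>0$, and put
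$$\|v\|^2:=|v_1+Rv_0|^2+\ep\textstyle\sum_j|v_j|^2,\qquad\Theta:=\log(\|v\|/|v_0|).$$
On eigenvectors $\Theta\le\log(R-\ga+\eta/2)$. On semistable objects $-C\le\Theta\le C\rho+C$ and $-\log|Z|\le C\rho+C$, by the hypotheses and periodicity.

Fix a small $\delta>0$, and then a large $\rho_1$. For small $\eta'>0$, Lemma \ref{L2} and periodicity give a maximum of
$$\Theta-\eta'\log|Z|-\delta(\rho-\rho_1)^2$$
at a stable object and a point with $\rho>\rho_0$. There
$$2\delta\ge\Delta_u\Theta=2\bigl(\|v\|^2\|Av\|^2-|\langle Av,v\rangle|^2\bigr)/\|v\|^4.$$
So the line of $v$ is close to an eigenline, and $\Theta\le\log(R-\ga+\eta)$ there if $\delta$ is small. Letting $\eta'\to0$ gives the same bound for all semistable objects on the line $\rho=\rho_1$. On that line we therefore have
$$\partial_\te\arg Z=\Re(Z'/Z)\le-\ga+\eta.$$
For $\te'$ slightly larger than $\te$, the top Harder--Narasimhan factor of $E$ at $\te'$ is semistable at $\te$, as in the proof of Lemma \ref{L2}. Its phase at $\te$ is at most $\phi^+(E)$. So $\phi^+(E)$ decreases at rate at least $(\ga-\eta)/\pi$. This gives $\phi^+(S^mE)\le\phi^+(E)-2m(\ga-\eta)$ at $u=\rho_1$, and the assertion follows.
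\end{proof}

\section{Floer cohomology}\label{S3}
From here to Section \ref{S6}, unless otherwise stated, $f$ is a polynomial on $V=\C^n$, $n\ge3$, with an isolated singularity at $0$. We put $\ga:=\at_0(f)$. For a smooth map $w:V\to\C$ set
$$X_w:=-i\nabla\Im w,\qquad\{w\}:=X_w(\Re w).$$
The flow of $X_w$ is Hamiltonian and preserves $\Im w$. We have $\{e^{i\te}w\}=\{w\}$. If $w$ is holomorphic, then $X_w=\nabla\Re w$.

\begin{lem}\label{L5}
There is a smooth $w_0:V\to\C$ which equals $f$ near $0$, is homogeneous of degree $2$ under $\R_{>0}$ outside a compact set, and has $\{w_0\}>0$ on $V\setminus0$.
\end{lem}

\begin{proof}
For $y\ne0$ put $Nf:=\sum y_k\partial_kf(y)$ and $Tf:=|y|\,\|df|_{y^\perp}\|$. We claim that $(Tf)^2+2\Re(\bar f\,Nf)>0$ for small $y\ne0$. Otherwise this fails along an analytic arc $y(s)\to0$ of some order $p>0$. Along the arc,
$$s\,df/ds=(p+o(1))Nf+O(s\,Tf),\qquad(Tf)^2\le2|f||Nf|.$$
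If $f\equiv0$ on the arc, then $Tf=Nf=0$, which is impossible. Otherwise $Nf/f$ has a positive limit, which is also a contradiction.

For $|\xi|=1$ set $w_0(e^s\xi):=e^{a(s)}f(e^{b(s)}\xi)$. Here $(a,b)=(0,s)$ for $s\ll0$, and $(a',b')=(2,0)$ for $s\gg0$. We also require $0\le a'\le2$, $b'\ge0$, $a'+b'>0$, and $e^b$ small. Then
$$|x|^2e^{-2a}\{w_0\}=(Tf)^2+b'|Nf|^2+a'\Re(\bar f\,Nf)>0.\qedhere$$
\end{proof}

The \L ojasiewicz inequalities and homogeneity give, for some $D\ge2$,
\begin{equation}\label{3.1}
\{w_0\}\ge c|dw_0|^2,\quad|w_0|\le C|x||dw_0|,\quad|dw_0|\ge c\min(|x|^D,|x|).
\end{equation}
For a small polynomial $b$ of degree at most $3$, put $f_b:=f+b$ and $w_b:=w_0+\chi b$. Here $\chi$ is a cutoff function equal to $1$ near $0$. Then $\{w_b\}>0$ away from the critical points of $f_b$ near $0$.

If these points are nondegenerate, $w_b$ is a symplectic Lefschetz fibration. A \emph{vanishing path} is an embedded path which starts at a critical value, avoids the others, and ends along a ray. It comes with a number $\tau\in\R$ such that the ray has direction $e^{i\tau}$. Over the ray, the thimble is swept out by the flow of $X_{e^{-i\tau}w_b}$. So on the thimble
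\begin{equation}\label{3.2}
\Re(e^{-i\tau}w_b)\ge c|x|^2-C.
\end{equation}

Our Lagrangians are properly embedded, contractible and graded, and Floer cohomology has coefficients in $\F_2$. As in \cite{Jo}, a grading of $A$ is a function $\alpha_A$ with $dx|_A\in e^{i\pi\alpha_A}\R_{>0}$. An intersection point with angles $\pi\te_k\in(0,\pi)$ from $A$ to $A'$ has degree $\sum\te_k+\alpha_A-\alpha_{A'}$.

We now explain how noncompactness is handled. A \emph{collar} of $A$ is a neighborhood with a compatible almost complex structure satisfying two conditions. First, $A$ is complete. Second, the balls of some fixed radius centered on $A$ are relatively compact and, together with $A$, have uniformly bounded geometry. Flowing a neighborhood of a vanishing cycle gives a collar of a thimble, and \eqref{3.2} holds on it. The graph of the flow of a Hamiltonian that is homogeneous of degree $2$ at infinity has a Euclidean collar. Collars pass to products and to symplectic images.

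Call $(A,A')$ \emph{tame} if the two have collars with relatively compact intersection. Given $M$, choose an almost complex structure equal to the collar structures along long compact parts of $A$ and $A'$, and standard on a wide spherical shell beyond them. Consider a holomorphic strip of area at most $M$ with an end near $A\cap A'$. By the monotonicity lemma \cite{Si}, its boundary cannot cross these parts, and then the strip cannot cross the shell. This holds whatever the structure is further out. We call such a choice a \emph{barrier}.

Areas of strips are differences of actions. So $HF^*(A,A')$ is defined in the usual way for a tame pair. Placing one barrier outside another shows that it does not depend on choices. A barrier survives small perturbations of $A$ and $A'$. Hence $HF^*$ is constant in smooth proper families of tame pairs whose intersections stay in a compact set.

For thimbles ending in different directions these are the usual groups, for which the open mapping theorem confines the strips. The $w_b$ agree outside a compact set, so their thimbles are objects of a single Fukaya--Seidel category $\cC$. It has finite-dimensional total $\Hom$ spaces. We use the following standard facts, see \cite[\S\S18--19]{Se1}, \cite[\S4]{Se3}, and for arbitrary coefficients \cite{Se2}, \cite{GPS}.
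\begin{itemize}
\item[(F1)] A graded thimble gives an object of $\cC$, which is constant under continuous changes of $b$, of the path and of $\tau$. If $\tau<\tau'<\tau+2\pi$, then $\Hom^*$ from the first object to the second is the Floer cohomology of the thimbles. Replacing $\tau$ by $\tau+2\pi$ for the same graded thimble is induced by an autoequivalence $S$, a shift of the Serre functor.
\item[(F2)] A distinguished system of paths gives a full exceptional collection, and $K_0(\cC)=H_n(B,F)$. For disjoint paths running to the right, there are no morphisms from the lower one to the upper one. Hurwitz moves act by mutations. In particular, moving a path across a critical value does not change its object modulo the crossed object.
\item[(F3)] Disjoint vanishing cycles give orthogonal objects. The two vanishing cycles of an $A_2$ point generate $D^b(A_2)$.
\end{itemize}

\part{Proof of the main theorems}

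\section{Growth of the monodromy functor}\label{S4}
\begin{prop}\label{P1}
For each $E\in\cC$ and $\eta>0$ there is $C$ such that $\Hom(E,S^mE[k])=0$ for $m\ge0$ and $k<2m(\ga-\eta)-C$.
\end{prop}

\begin{proof}
By jet transversality, the $b$ for which $f_b$ has a critical point near $0$ other than $A_1$ and $A_2$ form an analytic set of codimension at least $2$. Take a general plane through $0$ in the space of $b$, and a small sphere $\Sigma$ around $0$ in this plane. Then $\Sigma$ avoids that set. Its general point is Morse with distinct critical values.

Put $\la=e^u$ with $u=\rho+i\te$, and
$$Z^g_{u,b}(E):=\int_Ee^{-\la f_b}g\,dx,\qquad Z:=Z^1.$$
Here thimbles end with $\tau=-\te$ and are cut off at the fiber over $r_0e^{-i\te}$. The number $r_0$ is small but much larger than the critical values. These functions are holomorphic in $b$.

We first lift $Z$ to stability conditions for $\rho$ large and $b\in\Sigma$. Fix $(\te_0,b_0)$, say with $\te_0=0$. Order the distinct critical values $c_1,\dots,c_k$ of $f_{b_0}$ by decreasing imaginary part, and then by decreasing real part. A \emph{block} is a set of indices with the same imaginary part. Rays of small negative slope from the $c_a$ give a decomposition
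$$\cC=\langle\cC_1,\dots,\cC_k\rangle,\qquad\Hom(\cC_{a'},\cC_a)=0\ \text{ for }a'>a.$$
It is valid on a small convex neighborhood $U$ of $(\te_0,b_0)$. Each $\cC_a$ is an orthogonal sum of copies of $D^b(\F_2)$ and $D^b(A_2)$. Below, $o(1)$ means small when $U$ is small and $\rho$ is large.

\smallskip\noindent\emph{Step 1: one critical point.}
Consider a thimble starting in the direction $-\te$ at a Morse point with value $c$. Its \emph{geometric phase} is $-\Im(\la c)/\pi$ plus its grading at that point. By stationary phase this agrees with $\arg Z/\pi$ up to $o(1)$. On a summand $D^b(\F_2)$ we take this determination of the phase.

Near an $A_2$ point write $f_b=c+y_1^3/3-ay_1+\sum_{k>1}y_k^2$, and put $\zeta:=\la^{2/3}a$. The indecomposable objects $X_l$ $(l\in\Z)$ satisfy $X_{l+3}=X_l[1]$ and lie in triangles $X_{l-1}\to X_l\to X_{l+1}$. They correspond to the Airy contours, with integrals proportional to
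$$A_l(\zeta):=e^{\pi il/3}\Ai(e^{-2\pi il/3}\zeta).$$
Let $D_l$ be the closed sector of opening $2\pi/3$ bisected by the ray containing the zeros of $A_l$. On $D_l$ the functions $A_{l\pm1}$ do not vanish, and the uniform asymptotics of \cite{CFU} give
$$Z^g(X_{l\pm1})=\kappa\,e^{-\la c}A_{l\pm1}(\zeta)\,(g_0+o(1)).$$
Here $g_0$ is the value of $g$ at the $A_2$ point, and $\kappa$ is a power of $\la$ times a unit.

Normalize $\arg A_l(0)=\pi l/3$. On the edges of $D_l$, the difference $\arg A_{l+1}-\arg A_{l-1}$ equals $\pi-\arg(\Ai+i\operatorname{Bi})(s)$ with $s\ge0$. So it lies in $(\pi/2,2\pi/3]$. It is at most $2\pi/3$ on all of $D_l$, by the maximum principle and the asymptotics of $\Ai$.

Hence for $\zeta\in D_l$ there is a stability condition on $D^b(A_2)$ with charge $Z$ in which $X_{l\pm1}$ are stable. Their phases are $\arg A_{l\pm1}/\pi$ up to a common term and $o(1)$. The object $X_l$ is stable exactly when $X_{l+1}$ has the larger phase. On the edges all three objects are stable, so the definitions on adjacent sectors agree.

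As $\zeta\to\infty$ inside $D_l$, the $X_{l\pm1}$ are the two thimbles in the direction $-\te$. The object $X_{l+1}$ has the smaller phase, so the direction of $\operatorname{Ext}^1(X_{l+1},X_{l-1})$ agrees with (F2). The two phases differ from the geometric ones by even integers, up to $o(1)$. Let $e_l$ be the integer for $X_{l+1}$ minus that for $X_{l-1}$.

Across an edge, the thimble of smaller mass persists, and the other is unchanged modulo it. So both integers persist, but their roles are exchanged. This gives $e_{l+1}=-e_l$, and hence $e_l=e_{l+3}=0$. We can therefore choose the common term so that both phases are geometric.

We now have a stability condition on each $\cC_a$, with slicing $\mathcal P_a$. On its stable objects $|Z^g|\le C_g|Z|$, and $\log Z=-\la c_a+o(|\la|)$.

\smallskip\noindent\emph{Step 2: gluing.}
Call $\phi\in\R$ \emph{admissible} if its distance modulo $\Z$ from the phases of all these stable objects is at least $1/10\mu$. Here $\mu$ is the Milnor number. There are at most $2\mu$ such phases, so admissible numbers exist with room to spare.

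By \cite[\S1.4]{BBD}, the extension closure of the $\mathcal P_a(>\phi)$ is the aisle of a bounded t-structure. Its heart has finite length. The simple objects are the intermediate extensions $\widetilde T$ of the simple objects $T$ of the hearts $\mathcal P_a(\phi,\phi+1]$.

Perform this first inside a block. Then $\widetilde T$ is the cone of $\tau_{\le0}i^!T\to T$, where $i^!$ is the projection to the earlier categories of the block. Fix a generator $G$ and measure objects by $\dim\Hom^*(G,\cdot)$. The projections increase this by at most a constant factor. So do the truncations in each $\cC_a$, which has finitely many indecomposables up to shift. The same then holds for the glued truncations.

So $[\widetilde T]-[T]$ lies in a fixed finite set of classes from the earlier categories of the block. These have exponentially smaller integrals. Therefore
$$Z(\widetilde T)=Z(T)(1+o(1)),\qquad|Z^g(\widetilde T)|\le C_g|Z(T)|.$$

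The phases in two different blocks differ by at least $c|\la|$, and within a block they vary by $o(|\la|)$. So morphisms from the heart of an earlier block to that of a later one occur only in large positive degrees. There are none in the other direction. Thus the $\widetilde T$ are also the simple objects of the glued heart in $\cC$. Their charges lie in a proper closed subsector of the half-plane of phases $(\phi,\phi+1)$. This defines a stability condition on $\cC$, with $|Z^g|\le C_g|Z|$ on semistable objects.

It does not depend on $\phi$. Indeed, let $\phi<\phi'<\phi+1$ be admissible. The aisles are nested, so the second heart is the tilt of the first at a torsion pair. The torsion objects have charges of phase in $(\phi',\phi+1)$, and the torsion-free ones have charges of phase in $(\phi,\phi')$. So this is the Harder--Narasimhan torsion pair at $\phi'$. For fixed $\phi$ the heart is locally constant. We thus get a continuous lift over $U$.

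\smallskip\noindent\emph{Step 3: compatibility.}
Fix a point of $U$ at which $f_b$ is Morse and the numbers $\Im(e^{i\te}c)$ are distinct for the $\mu$ critical points. Let $\rho\to\infty$. The thimbles over the straight rays in the direction $-\te$ then have widely separated geometric phases. By (F2), their shifts with phases in $(\phi,\phi+1]$ are the simple objects of a heart.

Each $\langle\cC_1,\dots,\cC_a\rangle$ is generated by a subset of these thimbles. Indeed, the two systems of paths lie in a common simply connected region containing no other critical values. In the successive quotients these thimbles are the objects of Step 1, with the same phases. A glued t-structure is determined by its graded pieces. So this heart is that of Step 2.

This description does not involve $(\te_0,b_0)$. Hence the lifts over two neighborhoods agree at one point of their overlap for large $\rho$. By uniqueness of lifts they agree on the whole overlap. A finite cover of $(\R/2\pi\Z)\times\Sigma$ now gives a continuous lift for $\rho\ge\rho_0$ and $b\in\Sigma$. By construction $S$ carries $\si_{u+2\pi i}$ to $\si_u$.

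\smallskip\noindent\emph{Step 4: passing to $b=0$.}
Lemma \ref{L3} extends the lift to $b=0$. The extension is continuous in $u$ and equivariant, by uniqueness. It still satisfies $|Z^g|\le C_g|Z|$ on semistable objects. With \eqref{1.1} this gives $C(\si_u)\le Ce^{C\rho}$ for $0\le\te\le2\pi$.

By the deformation theorem we may therefore replace $Z_u$ by a sufficiently long finite part of its asymptotic expansion. This part is again equivariant, and its exponents are at least $\ga$. Lemma \ref{L4} now applies.
\end{proof}

\section{The rotating Hamiltonian}\label{S5}
Fix $m\ge1$, and let $\La$ be large depending on $m$. Let $w$ be $w_0$ or a fixed $w_b$. Let $\psi_\te$ be the flow of the time-dependent field $\La X_{e^{-im\te}w}$. Along its trajectories
\begin{equation}\label{5.1}
\tfrac d{d\te}\Re(e^{-im\te}w)=\La\{w\}+m\Im(e^{-im\te}w)\ge c|x|^2-C.
\end{equation}
Let $\Gamma$ be the graph of $\psi:=\psi_{2\pi}$, graded by continuation from the diagonal $\Delta$. By \eqref{5.1} the pair $(\Delta,\Gamma)$ is tame. Its Floer cohomology is the same for $w_0$ and $w_b$, since these agree outside a compact set.

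\begin{prop}\label{P2}
For each $\eta>0$ there is $C$, independent of $m$ and $\La$, such that $HF^k(\Delta,\Gamma)=0$ for $|k|<2m(\ga-\eta)-C$.
\end{prop}

\begin{proof}
All identifications below preserve degrees up to a sign and a shift independent of $m$ and $\La$. Take $w=w_b$ Morse, with critical values $c_i$ having distinct imaginary parts. Let $L_i(0)$ be the thimble over $c_i+\R_{\ge0}$. Let $L_i(\tau)$ be obtained by turning the end of this path continuously to the angle $\tau$. We can take $L_i(0)$ and $L_i(\pi)$ to be the unstable and stable manifolds of the flow $\varphi^T$ of $X_w$.

Put $A_T:=\{(\varphi^Ty,y)\}$ for $T\ge0$. The function $\Re w(y)-\Re w(x)$ is at most $0$ on $A_T$. It is at least $c|x|^2-C$ on $\Gamma=\{(x,\psi x)\}$. So the pairs $(A_T,\Gamma)$ are tame, with intersections in a fixed compact set. Hence $HF^*(\Delta,\Gamma)=HF^*(A_T,\Gamma)$.

A long trajectory with ends in a compact set spends most of its time near a critical point. There is only one such point, because $\Im w$ is preserved. By the inclination lemma, $A_T$ converges smoothly on compact sets to the disjoint union of the
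$$A^i:=L_i(0)\times L_i(\pi).$$
The gradings converge up to fixed shifts. The primitive of the Liouville form on the $i$-th sheet converges after subtracting $\pm T\Im c_i$, with one sign for all $i$.

The pairs $(A^i,\Gamma)$ are tame by the same inequality. Perturb $\Gamma$ on a compact set to make it transverse to them, and choose regular data with barriers for all of them. For large $T$ the generators for $(A_T,\Gamma)$ form one cluster for each $i$, and the clusters have widely separated actions. Strips within a cluster have bounded area, so they stay inside the barrier, where $A_T$ is close to $\bigsqcup A^i$. The action filtration therefore has graded pieces $CF^*(A^i,\Gamma)$.

Apply $\mathrm{id}\times\psi^{-1}$, use a product almost complex structure, and fold the strips along the diagonal. This identifies $HF^*(A^i,\Gamma)$ with $HF^*(\psi L_i(0),L_i(\pi))$. Now consider the pairs
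$$\bigl(\psi_\te L_i(0),\ L_i(\pi+m\te-2\pi m)\bigr),\qquad0\le\te\le2\pi.$$
By \eqref{3.2} and \eqref{5.1}, $\Re(e^{-im\te}w)$ is at least $c|x|^2-C$ on a collar of the first member. It is at most $C-c|x|^2$ on a collar of the second. So these pairs are tame, with intersections in a compact set. Our group is thus
$$HF^*(L_i(0),L_i(\pi-2\pi m))=\Hom^*(L_i(0),S^mL_i(0)),$$
by (F1). The assertion follows from Proposition \ref{P1}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}
Let $B$ be a small ball whose double lies in the region where $w_0=f$. Extend $G=G_m$ to the space $B\times U_m$ of jets with arbitrary origin $x_0\in B$. For $x_0\ne0$ it is a nonconstant affine function of the last coefficient. So cohomology with supports in $\{\Re G\ge0\}$ equals cohomology with supports in $\{x_0=0,\ \Re G\ge0\}$. In particular $k_m:=k_m(f,0)$ is the lowest degree in which $H^*(B\times U_m,\{\Re G<0\})$ is nonzero. Rotating $t$, we may use $\Im G$ in place of $\Re G$.

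\smallskip\noindent\emph{Step 1: a generating function.}
Take $w=w_0$ and $H_\te:=\La\Im(e^{-im\te}w_0)$. Let $x(\te)$ be a periodic orbit. Integrating the equality in \eqref{5.1} and using \eqref{3.1}, we get $\La\|dw_0(x)\|_{L^2}\le C\|x\|_{L^2}$. So $\|x'\|_{L^2}\le C\|x\|_{L^2}$, and $|x|\ge c\|x\|_{L^2}$ on a set of measure at least $c$. By \eqref{3.1} again, $\|x\|_{L^2}\le C\La^{-1/(D-1)}$. All actions are therefore $O(\La^{-2/(D-1)})=o(\ep)$, where $\ep:=(\log\La)^{-2}$.

Cut $H$ off outside a ball of large radius $R$. Then add $aR^2(1-\chi(x/\delta R))$, with $\delta$ and $a$ small. By \eqref{5.1} and homogeneity, the new periodic orbits lie where the added term is constant. By Sard's theorem we can choose $a$ so that their actions are $R^2$ times numbers bounded away from $0$. For large $R$, the Floer cohomology of the new Hamiltonian in the action window $[-\pi\ep,\pi\ep]$ is then $HF^*(\Delta,\Gamma)$. Indeed, the relevant strips stay inside a barrier in the unchanged region.

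Let $q$ be an odd integer close to $\La^3$, and put $\omega:=e^{2\pi i/q}$. Divide the flow into $q$ equal steps, with generating functions $h_l$ defined by $x'-x=-i\nabla h_l(\frac{x+x'}2)$. Write $z\in V^q$ as $z_l=z(\omega^l)$, where $z(t)=\sum_{|k|<q/2}\hat z_kt^k$. Chaperon's generating function \cite{Ch}, see also \cite{Al}, is
$$\Phi:=Q+\tfrac1\pi\textstyle\sum_lh_l(z_l),\qquad Q:=\sum_k\tfrac q\pi\tan\bigl(\tfrac{\pi k}q\bigr)|\hat z_k|^2.$$
Let $V_-$ be the space of negative modes. For a Hamiltonian that is constant at infinity, filtered Floer cohomology equals the cohomology of the sublevel sets of a generating function \cite{Vi}, \cite{MO}. So
\begin{equation}\label{6.1}
H^{k+\dim_\R V_-}(\{\Phi\le\ep\},\{\Phi\le-\ep\})\cong HF^{\pm k+C_n}(\Delta,\Gamma),
\end{equation}
where the sign is fixed and the integer $C_n$ depends only on $n$.

We evaluate $\Phi$ only at points $z$ of the following kind. The modes $0,\dots,m$ are close to a constant in $B$, and the others satisfy $\sum|k||\hat z_k|^2=O(\ep)$. The other modes then have supremum norm $O(\sqrt{\ep\log q})=o(1)$, so $w_0(z_l)=f(z_l)$. The Hamilton--Jacobi equation gives $h_l=2\pi q^{-1}H_{2\pi l/q}+O(\La^2/q^2)$ there. The modes with $|k|\ge q/(2\deg f)$ have $L^2$ norm $O(q^{-1/2})$. After removing them, the average of $\omega^{-ml}f(z_l)$ is exactly a Laurent coefficient. Hence
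\begin{equation}\label{6.2}
\Phi(z)=Q(z)+2\La\Im\bigl([t^m]f(z(t))\bigr)+o(\ep).
\end{equation}

\smallskip\noindent\emph{Step 2: linking.}
Suppose $k=k_m<\infty$. Take a class $\alpha$ of degree $k$ with supports in $\{x_0=0,\ \Im G\ge0\}$. Take a compact chain $\varsigma$ in $B\times U_m$, with $\Im G<0$ on $\partial\varsigma$, that pairs nontrivially with $\alpha$. Rescaling $t$ by a variable factor, we may assume that $\Im G\le1$ on $\varsigma$ and $\Im G\le-4$ on $\partial\varsigma$.

Let $P\subset V^q$ be the set where $\hat z_k=0$ for $k\le0$ and $\Im G\ge0$. Then $\alpha$ defines a class $\beta$ of degree $k+\dim_\R V_-$ with supports in $P$. By \eqref{6.2}, $\Phi\ge Q-o(\ep)$ on $P_0:=P\cap\{Q\le4\ep\}$. So $P_0\cap\{\Phi\le\ep\}$ is open and closed in $P\cap\{\Phi\le\ep\}$, and it does not meet $\{\Phi\le-\ep\}$. The part of $\beta$ supported on it is a class $\beta_0$ in the left side of \eqref{6.1}.

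Define $s>0$ by $2\La s^m=\ep/2$, and consider the chain
$$\mathcal T:=\{x(st)+y(t)\mid x\in\varsigma,\ y\in V_-,\ Q(y)\ge-2\ep\}.$$
We have $Q(x(st))=O(s^2)=o(\ep)$. Since $y$ has only negative modes,
$$[t^m]f\bigl(x(st)+y(t)\bigr)=s^m[t^m]f\bigl(x(t)+y(t/s)\bigr)=s^m\bigl(G(x)+o(1)\bigr).$$
So \eqref{6.2} gives $\Phi<\ep$ on $\mathcal T$ and $\Phi<-\ep$ on $\partial\mathcal T$. Moreover $\mathcal T\cap P\subset P_0$. Therefore $\langle\beta_0,\mathcal T\rangle=\langle\alpha,\varsigma\rangle\ne0$. By \eqref{6.1} and Proposition \ref{P2},
\begin{equation}\label{6.3}
k_m\ge2m(\ga-\eta)-C_\eta\quad\text{for all }m\ge1,\ \eta>0.
\end{equation}

\smallskip\noindent\emph{Step 3: removing the constant.}
We show that $k_{2m}\le2k_m$. Together with \eqref{6.3} this gives $k_m\ge2m\ga$.

On vectors of polynomials of degree less than $2m+2$, put
$$G^\delta(x):=\textstyle\sum\operatorname{Res}f(x(t))\,t\,dt/(t^2-\delta)^{m+1}.$$
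Consider the pair formed by $\{x(\pm\sqrt\delta)\in B\}$ and its subset $\{\Re G^\delta<0\}$. It is invariant under $t\mapsto-t$. For $\delta=0$ we have $G^0=G_{2m}$. For $\delta\ne0$ the space is $(B\times U_m)^2$, the involution exchanges the factors, and $2G^\delta$ is the sum of the two copies of $G_m$. On the fixed locus $G^\delta$ is $G_m$ in the variable $t^2-\delta$.

Take $\alpha$ and $\varsigma$ of degree $k=k_m$ as above, now for $\Re G$. Place $\varsigma$ in the fixed locus. If $k_{2m}>2k$, then for $\delta=0$ the class $\varsigma\times[\R P^k]$ vanishes in the $\Z/2$-equivariant homology of the pair. A chain bounding it is compact, so it also vanishes for small $\delta\ne0$.

For such $\delta$ the equivariant square of $\alpha$ is a class of the pair. Its restriction to the fixed locus is $\sum_i\operatorname{Sq}^i\alpha\cdot e^{k-i}$, where $e$ generates $H^1(\R P^\infty)$. Its value on $\varsigma\times[\R P^k]$ is $\langle\alpha,\varsigma\rangle\ne0$. This is a contradiction.

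\smallskip\noindent\emph{Step 4: arbitrary singularities.}
At a smooth point $G_m$ is a coordinate, so $k_m=\infty$. At a singular point, add to $f$ a small general function vanishing to order $m+1$. This does not change $G_m$, and by semicontinuity it does not decrease the minimal exponent. The new singularity is isolated, so it is a polynomial in suitable analytic coordinates. This completes the proof of Theorem \ref{T2}.\qed

\section{A Koszul complex on jet spaces}\label{S7}
Now let $f$ be reduced, with a possibly non-isolated singular point $0$. Let $B$ be a small coordinate ball around $0$. Let $I$ index the exceptional divisors meeting $\pi^{-1}(0)$. They cover $\pi^{-1}(0)$. Fix a rank one local system $L$ on the circle $S^1$. Coefficients are now complex.

Fix a large integer $j$, and put $m_i:=jN_i$. Consider the arcs of $Y$ which meet $E_i$ with order $j$ and meet no other exceptional divisor. Let $W_i$ be the closure of their image in a jet space of $B$ of large level. This is an analytic set of pure codimension $j\nu_i$, see \cite{ELM}. On it, $f$ vanishes to order at least $m_i$. Choose distinct segments $R_i:=[0,1)\xi_i\subset\C$ with $(-\xi_i)^{m_i}=1$.

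For $m\ge0$, $T\subset I$, and points $t_i\in R_i$ $(i\in T)$, set
$$P:=t^m\textstyle\prod_{i\in T}(t-t_i)^{m_i},\qquad\widehat P:=t^M\prod_{i\in T}(t-t_i)^M.$$
Here $M$ is large, and the cohomology groups below do not depend on it. Let $\cZ_T$ be the set of $((t_i),x,\te)$ with
$$x\in(\C[t]/\widehat P)^n,\quad x(0),x(t_i)\in B,\quad P\mid f(x),\quad\te\in S^1.$$
Put $v:=(f(x)/P)(0)$. Let $\cH_T\subset\cZ_T$ be defined by $\Re(e^{-i\te}v)\ge0$, and let $\cO_T$ be its complement.

Where $t_i\ne0$, the Chinese remainder theorem splits off the jet at $t_i$, and $v$ is divided by the positive number $(-t_i)^{m_i}$. So this part of $\cH_T$ contains the closed subset $\cH_{T\setminus i}\times W_i\times(R_i\setminus0)$. The same holds for $\cZ_T$ and $\cO_T$.

Currents supported on a closed subanalytic set compute its Borel--Moore homology \cite{Ka}. We use currents with values in $L$, and take the direct limit as the neighborhood of $0$ containing $x(0)$ shrinks. For $T'\subset T$, let $C(T,T')$ be this complex for the part of $\cH_T$ where $t_i\ne0$ for all $i\in T'$. There are two kinds of maps:
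\begin{align*}
C(T,T')&\to C(T,T'\cup i)&&(i\in T\setminus T'),\\
C(T,T')&\to C(T\cup i,T'\cup i)&&(i\notin T).
\end{align*}
The first is restriction. The second is the product with the integration current of $W_i\times(R_i\setminus0)$. Grade $C(\emptyset,\emptyset)$ by codimension, and the others so that these maps have degree $0$. They commute, with the usual signs. For $J\subset I$, let $K(J,m)$ be the total complex of the $C(T,T')[-|T'|]$ with $T'\subset T\subset J$.

The homotopy fiber of the restriction map is the complex of the locus $t_i=0$. So for $i\in J$ there is a distinguished triangle
\begin{equation}\label{7.1}
K(J,m)\to K(J\setminus i,m)\xrightarrow{\ u_i\ }K(J\setminus i,m+m_i)[2j\nu_i].
\end{equation}
The map $u_i$ takes the product with $W_i$ at $t_i$ and lets $t_i$ tend to $0$. Thus $K(J,m)$ is an iterated cone of shifts of the $K(\emptyset,m+\sum_{i\in T}m_i)$ with $T\subset J$. The shifts do not depend on $m$.

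\begin{lem}\label{L6}
The complex $K(I,m)$ is acyclic for every $m\ge0$.
\end{lem}

\begin{proof}
Write $Y$ as the blowup of an ideal $\mathfrak a$ with $\mathfrak a\cO_Y=\cO_Y(-\sum_{i\in I}r_iE_i)$ and $r_i>0$. Filter $C(T,T')$ by the total order of $\mathfrak a$ along $x$, minus $\sum_{i\in T}jr_i$. This is a filtration by closed supports, and all the maps respect it. The locus of large order has large codimension, so it does not affect a given degree. It suffices to show that the graded pieces are acyclic, with $M$ large compared with the order.

Where the total order of $\mathfrak a$ is constant, $x$ has a lift $y$ to $Y$, of slightly lower level, which varies continuously. Its total contact numbers $k_i$ with the $E_i$ are upper semicontinuous, and $\sum k_ir_i$ is constant. So they are locally constant. The graded complex therefore splits according to
$$a:=k-j\textstyle\sum_{i\in T}e_i\in\Z^I,$$
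where the $e_i$ are the unit vectors. The jets of $Y$ with prescribed contact divisors form an affine bundle over their image, which is a submanifold. This is the change of variables lemma \cite[Lemma 3.4]{DL}, see also \cite{BFLN}. Its proof by Hensel's lemma is uniform in the $t_i$. So we may compute with jets of $Y$.

All the maps commute with $y\mapsto y(0)$. Hence the summand for $a$ comes from a complex of sheaves on $Y$. Since $\pi$ is proper, it is enough to show that its stalk at each $y_0\in\pi^{-1}(0)$ vanishes. Near $y_0$ write
$$f=\tilde f\textstyle\prod_{i\in I_0}y_i^{N_i},\qquad I_0:=\{i\mid y_0\in E_i\}\ne\emptyset,$$
where $\tilde f$ is a further coordinate or is $1$.

By \eqref{7.1}, the stalk is an iterated cone of terms indexed by $T\subset I$. The term for $T$ involves only jets at $t=0$. They have contact vector $b=a+j\sum_{i\in T}e_i$, and $P=t^{m'}$ with $m'=m+\sum_{i\in T}m_i$. The term is zero unless $b\ge0$ and $b$ is supported in $I_0$. Note that $N\cdot b-m'=N\cdot a-m$, where $N\cdot b:=\sum N_ib_i$.

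Suppose $N\cdot a<m$. Then $P\mid f$ means that $\tilde f(y(t))$ vanishes to order $m'-N\cdot b$, and $v$ is a unit times the next coefficient. This coefficient is a free coordinate. A closed half-plane has no Borel--Moore homology, so every term vanishes.

Suppose $N\cdot a\ge m$. Either $a=0$, or $a$ has a positive entry. So either all terms vanish, or there is $p\in I_0$ with $a_p\ge0$. It suffices to show that $u_p$ maps the term for each $T\not\ni p$ isomorphically to the term for $T\cup p$.

Consider the jets of $Y$ with $y(0)$ near $y_0$, whose contact divisor with $E_i$ is defined by
$$P_i:=t^{b_i}\ \ (i\ne p),\qquad P_p:=t^{b_p}(t-t_p)^j.$$
They form a manifold which is smooth over $R_p$, and $P\mid f$ holds on it automatically. Put $z_i:=(y_i/P_i)(0)\ne0$ for $i\in I_0$. Then $v=0$ if $N\cdot a>m$, and $v=\tilde f(y(0))\prod z_i^{N_i}$ if $N\cdot a=m$. So the locus $\cH$ is the inverse image of a closed set under the map
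$$\bigl((\arg z_i)_{i\in I_0},\ \tilde f(y(0)),\ \te\bigr).$$
For the jets at $t=0$ with contact vector $b$, this map induces an isomorphism on cohomology with supports in that set. The same is true for the contact vector $b+je_p$.

A class in the first term is therefore a pullback. Its product with $[W_p]$ is the pullback to the part $t_p\ne0$ of our manifold. This extends over $t_p=0$ as a pullback, so its limit is the corresponding class in the second term. Hence $u_p$ is an isomorphism.
\end{proof}

\begin{lem}\label{L7}
Assume $k_m(f,x)\ge2m\ga'$ for all $m\ge1$ and all $x\in Z$ near $0$. Put $J:=\{i\in I\mid\nu_i\ge\ga'N_i\}$. Then $K(J,m)$ is acyclic for every $m\ge0$.
\end{lem}

\begin{proof}
Fix $x\in Z$, and consider the jets in $U_m$ on which $f$ has order $l<m$. The substitution $t\mapsto t+at^{m-l+1}$ changes $G_m$ by $la$ times the leading coefficient of $f$. So this set is a product with $\C$, on which $G_m$ is the projection. It contributes nothing to the Borel--Moore homology of $\{\Re G_m\ge0\}$.

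Thus the condition $t^m\mid f$ can be dropped in the fiber over $x$. By universal coefficients, the complex of sheaves on $B$ defined by $\cH_\emptyset$ then has all its costalks in degrees at least $2m\ga'$. It is constructible, so its stalks lie in degrees at least $2m\ga'-2n$. By \eqref{7.1}, for every $J'\subset I$,
\begin{equation}\label{7.2}
H^kK(J',m)=0\quad\text{for }k<2m\ga'-C,
\end{equation}
with $C$ independent of $m$.

Suppose $K(J',m)$ is acyclic for all $m\ge0$, and that $i\in J'$ has $\nu_i<\ga'N_i$. Then $u_i$ is a quasi-isomorphism in \eqref{7.1} for all $m$. So for every $s\ge0$,
$$H^kK(J'\setminus i,m)\cong H^{k+2sj\nu_i}K(J'\setminus i,m+sjN_i).$$
The right side vanishes for large $s$ by \eqref{7.2}. Starting from Lemma \ref{L6}, we can thus remove the elements of $I\setminus J$ one at a time.
\end{proof}

\section{Proof of Theorem \ref{T1} and Corollary \ref{C1}}\label{S8}
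We keep the notation of Section \ref{S7}.

\begin{prop}\label{P3}
Let $f$ and $\ga$ be as in Lemma \ref{L1}, and let $\ga'$ be as in Lemma \ref{L7}. Then $\ga'\le\nu_i/N_i\le\ga$ for some $i\in I$.
\end{prop}

\begin{proof}
Otherwise $\nu_i>\ga N_i$ for all $i$ in the set $J$ of Lemma \ref{L7}. Take $j$ so large that $j(\nu_i-\ga N_i)>2$ for $i\in J$. Take $m=0$, and let $L$ be given by the branches of $f^{-\ga}$. The space $\cO_\emptyset$ is homotopy equivalent to $B\setminus Z$. On it we have the closed form
$$\xi:=x(0)^*(f^{-\ga}dx),$$
with the branch determined by $\te$. Its class is nonzero by Lemma \ref{L1}.

For $T\subset J$, let $\mathcal W_T\subset\cO_T$ be the submanifold of regular points of
$$\textstyle\cO_\emptyset\times\prod_{i\in T}\bigl(W_i\times(R_i\setminus0)\bigr).$$
It is subanalytic, so it has locally finite volume in $\cO_T$. We estimate $\xi$ on it, in the Euclidean metric on the coefficients of $x$ and on the $t_i$ and $\te$.

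At a general point, the jet at $t_i$ lifts to $Y$ with contact order $j$ along $E_i$. When the jet and $t_i$ vary, the variation of the equation of $E_i$ vanishes to order at least $j-1$ at $t_i$. The Jacobian of $\pi$ vanishes to order $j(\nu_i-1)$. So for any $n$ tangent vectors, the polynomial $\det(\delta_1x(t),\dots,\delta_nx(t))$ is divisible by
$$\textstyle\prod_{i\in T}(t-t_i)^{j\nu_i-1}.$$
The quotient has bounded coefficients if the vectors have length at most $1$. Evaluate at $t=0$, and use $f(x(0))=v\prod|t_i|^{jN_i}$. Locally on $\cO_T$ we obtain
$$|\xi|\le C\textstyle\prod_{i\in T}|t_i|^{j(\nu_i-\ga N_i)-1}\quad\text{on }\mathcal W_T.$$

All the exponents exceed $1$. So $c_T:=\xi\wedge[\mathcal W_T]$ is a current on $\cO_T$. It is closed, since cutting off at $|t_i|=\delta$ produces an error which tends to $0$ with $\delta$. Its restriction to $t_i\ne0$ is the product of $c_{T\setminus i}$ with $W_i\times(R_i\setminus0)$.

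Let $K_\cZ$ and $K_\cO$ be defined like $K(J,0)$, with $\cZ_T$ and $\cO_T$ in place of $\cH_T$. With suitable signs, the $c_T$ form a cocycle of $K_\cO$. Its component for $T=\emptyset$ is $\xi$. There is a distinguished triangle $K(J,0)\to K_\cZ\to K_\cO$, and $K(J,0)$ is acyclic by Lemma \ref{L7}. So our cocycle comes from $K_\cZ$.

Project to the component $T=\emptyset$. Then the class of $\xi$ comes from $H^n(B\times S^1,L)$, which is zero because $n\ge2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $\ga:=\at(f)$. If $\ga\le1$, then $\ga$ is the log canonical threshold and the assertion is known. Assume $\ga>1$. Then $f$ is reduced.

The set where $\at_x(f)=\ga$ is closed. Shrink $X$ to an affine open set meeting it, and cut by general hyperplanes until it is finite and nonempty. This does not change the local minimal exponents. The resolution restricts to a log resolution whose numerical data are among the $(N_i,\nu_i)$. So we may assume that $\at_0(f)=\ga$ and $\at_x(f)>\ga$ for $x\ne0$ near $0$.

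Since $1<\ga\le n/2$, we have $n\ge3$. By Theorem \ref{T2} we can take $\ga'=\ga$ in Proposition \ref{P3}. This gives $\nu_i/N_i=\ga$ for some $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Put $\ga':=\inf_mk_m(f,x)/2m$. Theorem \ref{T2} gives $\ga'\ge\at_x(f)$. At the nearby points of $Z$ we have $k_m=\infty$. So Proposition \ref{P3} applies to every real number up to $\ga'$, and gives $\ga'\le\at_x(f)$.
\end{proof}

\part{Explicit computations}

\section{Example}\label{S9}
Let $f$ be homogeneous of degree $d\ge2$ with an isolated singularity, so that $\at(f)=n/d$. On the jets of order $l$ with $dl<m$, the function $G_m$ is a nonconstant affine function of the coefficient of $t^{m-(d-1)l}$. So only the linear space of jets of order at least $m/d$ contributes. There $G_m$ is zero if $d\nmid m$, and is $f$ of the leading coefficient if $d\mid m$. Hence
$$k_m(f,0)=\begin{cases}2n\lceil m/d\rceil&\text{if }d\nmid m,\\2nm/d+n&\text{if }d\mid m,\end{cases}$$
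in agreement with Corollary \ref{C1}.

Blowing up the origin gives a log resolution with a divisor of quotient $n/d$. Assume $n>d$, and blow up repeatedly the intersection of the newest exceptional divisor with the strict transform of $Z$. This produces the quotients $(n+l)/(d+l)$ for $l\ge1$, which decrease to $1$. So the divisor in Theorem \ref{T1} need not minimize $\nu_i/N_i$. The divisors of smaller quotient are those removed in Lemma \ref{L7}.

\end{document}
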